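\documentclass[12pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\df}{\operatorname{def}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}

\title[Steiner systems in the $k$-out and semirandom models]{Steiner systems in the $k$-out\\ and semirandom hypergraph models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $s\ge3$, and let every pair of points of $[n]$ pick $k$ random $s$-sets containing it. We show that for a constant $k=k(s)$, and $n$ satisfying the necessary divisibility conditions, the picked sets asymptotically almost surely contain an $(n,s,2)$-Steiner system. It follows that such a system can be built in $\Theta(n^2)$ rounds of the $r$-offer $s$-uniform semirandom process for every $r<s$, even when the player controls only one point of each hyperedge. It also follows that the threshold for these systems in the binomial random hypergraph has the conjectured order $n^{2-s}\ln n$. The proof repeatedly halves the number of uncovered pairs, using the same $k$ picks each time.
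\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{The model}
In each round of the \textbf{$r$-offer $s$-uniform semirandom process} \cite{BHKPSS,BMPR}, a player receives a uniformly random $r$-subset of $[n]$ and extends it to an $s$-set, which becomes a hyperedge. Molloy, Pra{\l}at and Sorkin \cite{MPS} showed that for $r\le2$ the player can build a perfect matching in a number of rounds proportional to its size.

They observe that the most natural strategy would be to generate a random $k$-out hypergraph, in which every point picks $k$ random hyperedges through it. They could not use it, for lack of a theorem giving an exact cover in so sparse and irregular a hypergraph. For perfect matchings, such a theorem was conjectured by Devlin and Kahn \cite{DK}, who proved its fractional relaxation.

We study this question one dimension higher. Call an $s$-subset of $[n]$ a \textbf{block}. An \textbf{$(n,s,2)$-Steiner system} is a set of blocks that covers every \emph{pair} exactly once. It thus consists of $n$ compatible perfect matchings, one in the link of each point. Put $\ell=\binom s2$, and call $n$ \textbf{admissible} if $s-1$ divides $n-1$ and $\ell$ divides $\binom n2$. Admissibility is necessary for a system to exist, and by Wilson's theorem \cite{Wil} it is sufficient for large $n$.

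In the \textbf{$k$-out model}, each pair has a \textbf{list} of $k$ blocks. Each entry is uniform among the blocks containing the pair, and all entries are independent. The union of the lists is denoted $H^s_{n,k}$.

\subsection{Our contribution}
We prove that lists of constant length suffice, for every block size.

The usual way to find a spanning structure in a random hypergraph is to construct a spread distribution on its copies and apply \cite{FKNP}. That argument exposes about $\ln n$ independent random hypergraphs, each of which shrinks the uncovered part by a constant factor. The binomial model needs them all, just to cover every pair.

We also take about $\ln n$ steps, but every step consults the same lists. This is possible because of a simple observation: whether a given set $R$ of pairs can be the uncovered part of a partial system does not depend on the lists of the pairs in $R$. We show that these lists repair most of $R$, with a failure probability small enough for a union bound over $R$.

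The repair draws on a sparse reserve of pairs, whose unused part must then be covered exactly. For this we prove that a uniformly random clique decomposition of a sparse typical graph is almost optimally spread (Theorem~\ref{thm:spread}).

\subsection{Our results}
An event holds \textbf{asymptotically almost surely} (\textbf{a.a.s.}) if its probability tends to $1$ as $n\to\infty$ through admissible values.

\begin{theorem}\label{thm:main}
For every $s\ge3$ there is a constant $k$ such that $H^s_{n,k}$ a.a.s.\ contains an $(n,s,2)$-Steiner system.
\end{theorem}

This determines the order of the construction time in the semirandom process, for every offer size that leaves the player any choice.

\begin{theorem}\label{thm:semi}
For every $s\ge3$ there is a constant $C$ such that, for every $1\le r<s$, the player in the $r$-offer $s$-uniform process can a.a.s.\ build a hypergraph containing an $(n,s,2)$-Steiner system within $Cn^2$ rounds.
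\end{theorem}

A system has $\binom n2/\ell$ blocks, so both theorems are optimal apart from the constants. The strategy is explicit, but we give no efficient algorithm for locating the system in the hypergraph built.

We also obtain the case of $(n,s,2)$-Steiner systems in the threshold conjecture of Kang, Kelly, K\"uhn, Methuku and Osthus \cite{KKKMO}.

\begin{corollary}\label{cor:thr}
For every $s\ge3$ there is a constant $C$ such that, if blocks are present independently with probability $Cn^{2-s}\ln n$, then a.a.s.\ they contain an $(n,s,2)$-Steiner system.
\end{corollary}

\subsection{Outline}
Section~\ref{sec:back} reviews earlier work and states the results we quote. Section~\ref{sec:lemmas} describes the proof and collects general lemmas. Section~\ref{sec:spread} treats decompositions of typical graphs. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:ext} deduces Theorem~\ref{thm:semi} and Corollary~\ref{cor:thr}.

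\section{Background}\label{sec:back}

For graphs, two picks per vertex give a perfect matching \cite{Wal,Fri}. For hypergraphs, perfect matchings were found in the random regular model in \cite{CFMR}, and in the binomial model with logarithmic degrees by Johansson, Kahn and Vu \cite{JKV}. In the semirandom hypergraph process, \cite{BMPR,BPR} study fixed subgraphs, and \cite{MPS} studies matchings and loose cycles.

Steiner triple systems ($s=3$) appear among $O(n^2\ln n)$ uniformly random triples. This was proved by Keevash \cite{KeeT} and by Jain and Pham \cite{JP}, following \cite{SSS,KKKMO}. For general $s$, the best bound we know of is due to Delcourt, Kelly and Postle \cite{DKP}. They require density $n^{-(s-6)/2}$, that is, about $n^{s/2+3}$ blocks. Theorem~\ref{thm:main} uses $O(n^2)$ blocks.

\medskip
We now fix notation. Throughout, $s$ is fixed and $n$ is large. Graphs are identified with their edge sets, and a block with the clique on it. A \emph{clique} always has $s$ points. A \emph{packing} $M$ in a graph $G$ is a set of edge-disjoint cliques. It covers the graph $\partial M$, and its \emph{leave} is $G-\partial M$. A \emph{decomposition} is a packing with empty leave, and $N(G)$ is the number of decompositions. A graph is \emph{divisible} if $s-1$ divides its degrees and $\ell$ divides its number of edges.

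Let $h=h(s)$ be a large constant. A graph on $[n]$ is \emph{$(\eps,\sigma)$-typical} if any $j\le h$ points have $(1\pm\eps)\sigma^jn$ common neighbours. A \emph{cap} on a pair $e$ consists of the other $\ell-1$ pairs of a block containing $e$. An $(\eps,\sigma)$-typical graph contains $(1\pm O(\eps))D$ caps on every pair, where
\[
D=D(\sigma)=\sigma^{\ell-1}n^{s-2}/(s-2)! .
\]
A random set $X$ is \emph{$q$-spread} if $\Pr(S\subseteq X)\le q^{|S|}$ for all $S$.

We use the Chernoff, bounded differences and Talagrand inequalities \cite{JLR,McD2}, and the following three results. Here $\alpha_0=\alpha_0(s)\in(0,1/2)$ is sufficiently small, and we put $\alpha=\alpha_0/(4\ell)$.

\begin{theorem}[Keevash \cite{KeeE}]\label{thm:kee}
Every divisible $(\eps,\sigma)$-typical graph with $\sigma\ge n^{-\alpha_0}$ and $\eps\le\alpha_0\sigma^{1/\alpha_0}$ has a decomposition.
\end{theorem}

\begin{theorem}[absorbers \cite{GKLO}]\label{thm:abs}
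For every divisible graph $\Gamma$ there is a graph $\Gamma'$, in which $V(\Gamma)$ is independent, such that both $\Gamma'$ and $\Gamma\cup\Gamma'$ have decompositions.
\end{theorem}

\begin{theorem}[random greedy packing \cite{BB,GJKKL}]\label{thm:greedy}
Let $G$ be a graph on $[n]$ with minimum degree at least $\sqrt n$. Let $\cK$ be a family of its cliques with every edge in $(1\pm n^{-1/4})d$ members, where $d\ge n^{s-7/3}$. Then $\cK$ contains at least $(de^{1-\ell})^{|G|/\ell}\exp(-n^{2-\alpha_0})$ packings whose leave has maximum degree at most $n^{1-\alpha_0}$.
\end{theorem}

The last statement is the usual counting form of the analysis of the random greedy process. With $\mu=|G|/\ell$, and up to factors $1\pm n^{-\Omega(1)}$, the process a.a.s.\ lasts $\mu$ steps, has $(1-i/\mu)^\ell d\mu$ choices at step $i$, and uses $\deg(v)/(s-1)$ cliques at each point $v$. Multiplying the numbers of choices and dividing by the number of orderings gives the bound.

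\section{Outline, and lemmas on spread distributions}\label{sec:lemmas}

Besides the lists, we may use a binomial random set of $O(n^2)$ blocks (Lemma~\ref{lem:compare}). We set aside disjoint sparse random graphs $Z_1,\dots,Z_L$, called \emph{reserves}, and pack most of what remains. Step $i$ releases $Z_i$ and uses it to halve the main part $R$ of the leave.

In such a step, a pair of $R$ is covered by a block from its list whose cap lies in $Z_i$. For a given reserve this is unlikely to be possible. However, so many reserves give the same $R$ that we can choose the reserve to fit the lists (Lemma~\ref{lem:hit}). The rest of the reserve is still spread. If it has density $\sigma$, it can be covered using only $\sigma^{1/4}n^2$ binomial blocks (Lemma~\ref{lem:sprinkle}), and these costs are summable.

A step requires $R$ to have small maximum degree, and it adds to the leave a few pairs over which we have no such control. The steps are therefore grouped into epochs of three phases. \textbf{Phase~1} rebuilds the links of points that have high degree in the leave, which creates many uncovered pairs, all at points of low degree. \textbf{Phase~2} covers most of these pairs. \textbf{Phase~3} shrinks what remains.

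\medskip
The first lemma uses a coupling in the style of McDiarmid \cite{McD1}.

\begin{lemma}[comparison]\label{lem:compare}
Let $W$ contain each block independently with probability $pn^{2-s}$, where $p$ is constant. Then $H^s_{n,k+\lceil2p\rceil}$ is at least as likely as $H^s_{n,k}\cup W$ to contain a Steiner system.
\end{lemma}
\begin{proof}
We may replace $W$ by the union, over all pairs $e$, of independent sets $W_e$, each containing the blocks through $e$ with probability $pn^{2-s}$. Now replace the sets $W_e$, one at a time, by $\lceil2p\rceil$ new list entries. Condition on everything except $W_e$, and suppose that no system is present yet. A system has exactly one block through $e$. So a system appears precisely when we hit a certain set of blocks through $e$, of relative size $x$, say. The set $W_e$ misses it with probability at least $e^{-2px}$, and the new entries miss it with probability at most $e^{-2px}$.
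\end{proof}

The next device is familiar from \cite{GLMWZ,ALWZ,KZ}.

\begin{lemma}[core]\label{lem:core}
Suppose that $\Pr(S\subseteq X)\le\Lambda q^{|S|}$ for all $S$, and let $u>1$. There is a set $S_0$, with $u^{|S_0|}\le\Lambda$ and $\Pr(S_0\subseteq X)>0$, such that $X\setminus S_0$ is $uq$-spread conditional on $S_0\subseteq X$. The same holds if $q$ varies from element to element.
\end{lemma}
\begin{proof}
Take a maximal $S_0$ with $\Pr(S_0\subseteq X)\ge(uq)^{|S_0|}$.
\end{proof}

We need the spread lemma of \cite{ALWZ,FKNP} stopped after $t$ rounds. The proof is the minimal fragment argument of Park and Pham \cite{PP}.

\begin{lemma}[sprinkling]\label{lem:sprinkle}
Let $X$ be $q$-spread with $|X|\le m$, and let $\gamma\le1/10$. Let $W$ be a binomial random set of density $tq/\gamma^2$, where $t$ is a positive integer. With failure probability at most $2t(e\gamma)^{\max\{1,\gamma^tm\}}$, some value $X'$ of $X$ has $|X'\setminus W|<\gamma^tm$.
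\end{lemma}
\begin{proof}
First let $t=1$ and $p=q/\gamma^2$. Among the values $X'\subseteq X\cup W$, choose one minimising the size of $T=X'\setminus W$. Note that $T\subseteq X$. For each set $U$ containing a value, fix such a value $\chi(U)$. Minimality gives $T\subseteq\chi(W\cup T)$, so
\[
\Pr(|T|=j)\le\sum_U\ \sum_{S\subseteq\chi(U),\,|S|=j}\Pr(W=U\setminus S)\,q^j\le\binom mj(q/p)^j .
\]
This is at most $(e\gamma)^j$ for $j\ge\gamma m$. Given $W$, the set $T$ is still $q$-spread. For general $t$, discard the outcomes with $|T|\ge\gamma m$, and repeat with $T$ in place of $X$ and an independent copy of $W$.
\end{proof}

The following lemma supplies the small failure probability needed for our union bound. For vectors $x\in\prod_e\Omega_e$, write $x_I$ for the restriction to $I$, and put $\pi(I)=\prod_{e\in I}|\Omega_e|^{-1}$.

\begin{lemma}[hitting]\label{lem:hit}
Fix $\eta>0$, and let $\kappa$ be a sufficiently large integer. Let $F$ be a random array with at most $m$ rows, where row $e$ consists of $\kappa$ elements of a finite set $\Omega_e$. Suppose that the law of $F$ has density at most $\exp(m/\sqrt\kappa)$ with respect to the uniform law. Form a vector $f$ by independently choosing a uniformly random cell in each row.

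Then for all but a $\kappa^{-\eta m/2}$ fraction of the vectors $x$, there is a set $I$ omitting at most $2\eta m$ rows such that
\begin{equation}\label{eq:hit}
\Pr(f_I=x_I)\ge\tfrac14\exp(-\kappa^{-1/20}m)\,\pi(I).
\end{equation}
\end{lemma}
\begin{proof}
Suppose not, and let $x$ be uniform among the exceptional vectors. By Lemma~\ref{lem:core}, after conditioning on at most $\eta m$ coordinates we have $\Pr(x_S=z)\le\kappa^{|S|/2}\pi(S)$ for every set $S$ of other rows and every $z$. Discard the conditioned rows.

Take a uniform array and overwrite a random cell of each row $e$ by $x_e$. Call the result $F^*$. Let $\Lambda_I$ be the density of its rows in $I$, and $\Lambda$ the density of all its rows, relative to the uniform law $\mathsf u$. Then
\[
\E\Lambda_I(F)=\E_x\big[\Pr(f_I=x_I)/\pi(I)\big].
\]
For a contradiction, it suffices to find $I$ omitting at most $\eta m$ further rows with $\E\Lambda_I(F)\ge\frac14\exp(-\kappa^{-1/20}m)$. If $x'$ is an independent copy of $x$, then
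\begin{equation}\label{eq:second}
\E_{\mathsf u}\Lambda^2=\E\prod_e\Big(1-\frac1\kappa+\frac{|\Omega_e|}\kappa\mathbf 1[x_e=x'_e]\Big)\le\sum_S\kappa^{-|S|/2}\le\exp(m/\sqrt\kappa).
\end{equation}
If $m\le\kappa^{1/3}$, Chebyshev's inequality gives $\mathsf u(\Lambda<1/2)\le8\kappa^{-1/6}$. Hence $\E\Lambda(F)\ge1/4$.

Otherwise put $d=\kappa^{-1/10}m$. The number $T$ of sets $I$ omitting at most $d$ rows is at most $(e\kappa^{1/10})^d$. Let $\cG$ consist of the arrays with $\Lambda_I\ge1/(2T)$ for all these $I$. As $\Lambda_I$ is a density, $\Pr(F^*\in\cG)\ge1/2$. By \eqref{eq:second} and Cauchy--Schwarz, $\mathsf u(\cG)\ge\frac14\exp(-m/\sqrt\kappa)$.

Let $\cG'$ consist of the arrays that differ from every member of $\cG$ in more than $d$ rows. The bounded differences inequality gives $\mathsf u(\cG)\mathsf u(\cG')\le\exp(-d^2/m)$, so
\[
\Pr(F\in\cG')\le4\exp(2m/\sqrt\kappa-\kappa^{-1/5}m)\le1/2 .
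\]
Therefore some $I$ has $\E\Lambda_I(F)\ge1/(4T^2)$, which is enough.
\end{proof}

The last two lemmas concern packings. The first is a weighted form of the bound of Linial and Luria \cite{LL}.

\begin{lemma}[upper bound]\label{lem:upper}
Give the cliques of a graph $G$ on $[n]$ weights $w(B)\in[0,2]$ with total at most $d|G|/\ell$, where $d\ge n^{s-2-\alpha_0/2}$. Summing over the packings whose leave has at most $n^{2-\alpha_0}$ edges,
\[
\sum_M\prod_{B\in M}w(B)\le(de^{1-\ell})^{|G|/\ell}\exp(n^{2-\alpha}).
\]
\end{lemma}
\begin{proof}
Fix $|M|=\mu$ and put $\lambda=n^{2-\alpha_0/2}$. List $M$ as $B_\mu,\dots,B_1$, and let $Q_j$ be the total weight of the cliques edge-disjoint from $B_\mu,\dots,B_{j+1}$. The weighted random greedy process produces this list with probability $\prod_jw(B_j)/Q_j$. So these products sum to at most $1$.

Now list a given $M$ in random order. The cliques that meet the leave, or share three points with a block of $M$, have total weight $O(d\lambda)$. Any other clique shares a pair with $\ell$ different blocks. Hence $\E Q_j\le d\mu\big((j/\mu)^\ell+O(\lambda/\mu)\big)$. By Jensen's inequality, the packings of size $\mu$ contribute at most
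\[
\frac{(d\mu)^\mu}{\mu!}\prod_{j=1}^\mu\big((j/\mu)^\ell+O(\lambda/\mu)\big)\le(de^{1-\ell})^\mu\exp\big(O(\ln n+\lambda^{1/\ell}\mu^{1-1/\ell})\big).
\]
Here we used $\int_0^\infty\ln(1+(z/x)^\ell)\,dx=O(z)$. Finally, sum over $\mu\le|G|/\ell$.
\end{proof}

\begin{lemma}[near-decompositions]\label{lem:near}
Let $G$ be $(\eps,\sigma)$-typical, with $\eps$ sufficiently small and $\sigma\ge n^{-\alpha}$.
\begin{enumerate}[(i)]
\item For some $d=(1-O(\eps))D$, at least $(de^{1-\ell})^{|G|/\ell}\exp(-n^{2-\alpha})$ packings in $G$ have a leave of maximum degree at most $n^{1-\alpha}$.
\item There is an $O(1/D)$-spread random packing in $G$ whose leave has $O(n^{2-\alpha})$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
We first boost regularity, as in \cite{GKLO}. Give every clique weight $1/D$, so that each edge $e$ has total weight $1-c_e$ with $c_e=O(\eps)$. On $s+2$ points, the inclusion matrix of pairs and $s$-sets is invertible. So for each copy $Q$ of $K_{s+2}$ containing $e$, there is a bounded signed weighting of the cliques of $Q$ with total $1$ on $e$ and $0$ on all other pairs. For every $e$, add $c_e$ times the average of these weightings over $Q$.

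An edge lies in $\Theta(D\sigma^{2s+1}n^2)$ copies $Q$, and a clique in $O(\sigma^{2s+1}n^2)$. The new weights are thus $(1\pm O(\eps))/D$, and they total exactly $1$ on every edge. Sample each clique with $d$ times its weight as probability, for a suitable $d=(1-O(\eps))D$. This a.a.s.\ gives a family $\cK$ to which Theorem~\ref{thm:greedy} applies, proving (i).

Let $M$ be uniform among the packings given by that theorem. Lemma~\ref{lem:upper}, applied to $G-\partial F$ with the indicator of $\cK$ as weight, gives $\Pr(F\subseteq M)\le(e^{\ell-1}/d)^{|F|}\exp(3n^{2-\alpha})$. Part (ii) follows from Lemma~\ref{lem:core} with $u=2$.
\end{proof}

\section{Spread decompositions of typical graphs}\label{sec:spread}

\begin{theorem}\label{thm:spread}
There is $A=A(s)$ such that the following holds for every $c>0$ and large $n$. Let $G$ be divisible and $(\sigma^A,\sigma)$-typical, where $n^{-1/A}\le\sigma\le n^{-c}$. Then $G$ has a decomposition, and a uniformly random one is $(\sigma^{-1/2}/D)$-spread.
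\end{theorem}

In this section implicit constants may depend on $c$. A quantity is \emph{negligible} if it is $O(\sigma^{f(A)})$, where $f$ depends only on $s$ and $f(A)\to\infty$ as $A\to\infty$. We write $\xi$ for a negligible quantity, which may change from line to line. Negligibility survives taking roots, and multiplication by $\ln n$ or by a power of $\sigma$ depending only on $s$. Also $n^{-\alpha}$ is negligible.

For a graph $Y$, put $d(Y)=D(2|Y|/n^2)$ and define its \emph{deficit}
\[
\df(Y)=\frac{|Y|}\ell\big(\ln d(Y)-\ell+1\big)-\ln N(Y).
\]
The first claim follows Keevash's method for counting designs \cite{KeeC}.

\begin{claim}\label{cl:def}
$\df(G)\le\xi n^2$.
\end{claim}
\begin{proof}
Put each edge of $G$ in $G_1$ with probability $\beta=\sigma^{\sqrt A}$, and apply Lemma~\ref{lem:near}(i) to $G-G_1$. A.a.s., the union of $G_1$ with any of the resulting leaves is $(\sigma^{\alpha A/2},\beta\sigma)$-typical. It is divisible, so Theorem~\ref{thm:kee} decomposes it. This adds at most $\beta n^2$ blocks, so each decomposition of $G$ arises at most $\exp(\xi n^2)$ times.
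\end{proof}

The main work is to show that putting a block back increases the number of decompositions by the expected factor.

\begin{lemma}[switching]\label{lem:switch}
Let $F$ be a packing in $G$ with $|F|\le\xi n^2$. Suppose that $G'=G-\partial F$ has deficit at most $\xi n^2$, degrees $\Omega(\sigma n)$ and codegrees $\Omega(\sigma^2n)$. Then $N(G'\cup T)=\Omega(D)\,N(G')$ for every $T\in F$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Let $M$ be a uniform decomposition and $F$ a packing. By Claim~\ref{cl:def} and Lemma~\ref{lem:upper}, there is a negligible $\xi_0$ with
\[
\Pr(F\subseteq M)=N(G-\partial F)/N(G)\le(e^{\ell-1}/D)^{|F|}\exp(\xi_0n^2).
\]
So we may assume that $|F|\le\xi_0n^2$.

Form $F'$ by discarding each block of $F$ with probability $\gamma=c/(8s)$. One block affects a degree or codegree by $O(1)$. So with positive probability $|F'|\ge(1-2\gamma)|F|$, and $G-\partial F'$ has degrees $\Omega(\sigma n)$ and codegrees $\Omega(\sigma^2n)$.

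We claim that $N(G-\partial F'')\le(C/D)^{|F''|}N(G)$ for every $F''\subseteq F'$, if $C$ is a large constant. A minimal counterexample $F''$ is nonempty and has $\df(G-\partial F'')\le\df(G)+O(|F''|\ln n)\le\xi n^2$. Lemma~\ref{lem:switch} then gives a smaller counterexample, a contradiction. Since $D^{2\gamma}\le\sigma^{-1/4}$, we conclude that $\Pr(F\subseteq M)\le(C/D)^{|F'|}\le(C\sigma^{-1/4}/D)^{|F|}$.
\end{proof}

We now prove Lemma~\ref{lem:switch}. As in \cite{JKV}, a small deficit forces most cliques to lie in about the right fraction of the decompositions. It says nothing about the cliques through the points of $T$. At those points, our switching will remove only blocks that actually belong to the current decomposition.

\subsection{The gadget}
We construct a fixed graph $\Phi\supseteq T$, together with blocks called \emph{old} and \emph{new}.

\begin{enumerate}[(G1)]
\item For each pair $uv$ of $T$, add a new block consisting of $u$, $v$ and $s-2$ fresh \emph{$x$-points}. Each $u\in T$ is now adjacent to $(s-1)(s-2)$ $x$-points.
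\item Take a finite $(s-1)$-regular bipartite graph without $4$-cycles, and call the nodes on its two sides old and new. Delete one new node, and call its $s-1$ neighbours special. No remaining node has two special neighbours. For each $u\in T$, take $s-2$ disjoint copies of this graph, and match their special nodes with the $x$-points adjacent to $u$. Introduce a fresh \emph{$y$-point} for each edge of these copies. Every node gives a block, old or new as the node is. It consists of $u$, the $y$-points of the edges at the node, and the matched $x$-point if the node is special.
\item For each pair that lies in an old block and contains no point of $T$, add a new block consisting of this pair and $s-2$ fresh \emph{$z$-points}.
\end{enumerate}

The new blocks are edge-disjoint. So are $T$ and the old blocks, and all their pairs lie in new blocks. The remaining pairs of the new blocks therefore form a divisible graph $\Gamma$, which contains no point of $T$.

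\begin{enumerate}[(G4)]
\item Add the graph $\Gamma'$ of Theorem~\ref{thm:abs}, using fresh points outside $V(\Gamma)$. Fix decompositions $\cA^-$ of $\Gamma\cup\Gamma'$ and $\cA^+$ of $\Gamma'$, and let $\cA$ be their disjoint union.
\end{enumerate}

Let $g^-$ and $g^+$ be the numbers of old and new blocks. The graph $\Phi$ is decomposed by $T$, the old blocks and $\cA^-$. It is also decomposed by the new blocks and $\cA^+$. Hence
\begin{equation}\label{eq:balance}
g^++|\cA^+|=1+g^-+|\cA^-| .
\end{equation}
We may assume that $h\ge|V(\Phi)|$. Put $\Psi=n^{|V(\Phi)|-s}\sigma^{|\Phi|-\ell}$. All embeddings of $\Phi$ will fix $T$ pointwise.

\subsection{Colour classes}
Use the $q=|\cA|+1$ colours $\{0\}\cup\cA$. Let $M$ be a uniform decomposition of $G'$, put $\mu=|M|$, and colour the blocks of $M\cup F$ independently and uniformly. Edges inherit the colours of their blocks. By bounded differences, a.a.s.\ the following hold.
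\begin{enumerate}[(T1)]
\item Any $j\le h$ points are joined, in any prescribed colours, to $(1\pm\xi)(\sigma/q)^jn$ common neighbours in $G$.
\item The edges of $G'$ with colour $0$ form a graph with degrees $\Theta(\sigma n)$ and codegrees $\Theta(\sigma^2n)$.
\end{enumerate}
Let $Y$ be a colour class of $G'$. A clique $B$ of $G'$ is \emph{bad} for $Y$ if
\[
B\subseteq Y\ \text{ and }\ N(Y-B)<\frac{N(Y)}{3d(Y)},\qquad\text{or}\qquad B\subseteq G'-Y\ \text{ and }\ N(Y\cup B)<\frac{d(Y)N(Y)}3 .
\]

\begin{claim}\label{cl:bad}
A.a.s., at most $\xi n^s$ cliques are bad for $Y$.
\end{claim}
\begin{proof}
Call a graph $U$ with $\Theta(\sigma n^2)$ edges \emph{full} if it has $(1\pm\xi)d(U)|U|/\ell$ cliques and $\df(U)\le\xi n^2$. By Lemma~\ref{lem:upper}, the first condition alone implies $\df(U)\ge-\xi n^2$.

Suppose that $U$ is full, and take any set $\cK$ forming a fraction $z$ of its cliques. Apply Lemma~\ref{lem:upper} with weight $1+\vartheta$ on $\cK$ and $1$ elsewhere. By Jensen's inequality, the expected fraction of a uniform decomposition that lies in $\cK$ is at most $(\vartheta z+\xi)/\ln(1+\vartheta)$. Taking $\vartheta=\sqrt\xi$, we obtain:
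\begin{itemize}
\item[($*$)] A random block of a uniform decomposition of a full graph is within negligible total variation distance of a uniformly random clique.
\end{itemize}

Next we show that $Y$ and $G'-Y$ are full, except with negligible probability. Their clique counts follow from (T1) and $|F|\le\xi n^2$. Condition on $Y$ having $j=p\mu$ blocks, and let $\mathsf h$ be the binary entropy function, to base $e$. There are at most $e^{\ell\mu\mathsf h(p)}$ possible graphs $Y$, and each has probability
\[
\frac{N(Y)N(G'-Y)}{\binom\mu jN(G')}\le(\mu+1)\exp\big(\df(G')-\df(Y)-\df(G'-Y)-\ell\mu\mathsf h(p)\big).
\]
So $\df(Y)+\df(G'-Y)\le\df(G')+n$ except with probability $e^{-\Omega(n)}$. As both deficits are at least $-\xi n^2$, both graphs are full.

A clique $B\subseteq Y$ lies in a uniform decomposition of $Y$ with probability $N(Y-B)/N(Y)$. Thus ($*$) bounds the number of bad cliques of the first kind.

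For the second kind, let $B$ be a random block of $M$ outside $Y$. If $Y$ is full then so is $Y\cup B$, since $N(Y\cup B)\ge N(Y)$. Given $Y\cup B$, the block $B$ is a random block of a uniform decomposition of $Y\cup B$. So by ($*$), it is bad for $Y$ with negligible probability. On the other hand, given $Y$, it is a random block of a uniform decomposition of $G'-Y$. By ($*$) again, it is then almost uniform among the cliques of $G'-Y$. Markov's inequality completes the proof.
\end{proof}

\subsection{Counting the switchings}
A \emph{state} of a graph consists of a packing $M_0$ and a partition of its leave into graphs $Y_B$, $B\in\cA$. Its \emph{weight} is $\prod_BN(Y_B)$. A coloured decomposition gives a state, in which $M_0$ is the set of blocks of colour $0$. The total weight of the states of $G'$ is $q^\mu N(G')$, and that of the states of $G'\cup T$ is $q^{\mu+1}N(G'\cup T)$. At least half of the former comes from states that satisfy (T1), for some colouring of $F$, as well as (T2) and the bound of Claim~\ref{cl:bad} for every colour. Call these states \emph{regular}.

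We use the following form of the counting lemma. Suppose we have boundedly many \emph{clusters} of points. Each cluster has a set of possible images, called \emph{options}, in which any point of $[n]$ occurs $O(1)$ times. Between any two clusters, at most one pair is required to land in a prescribed $(\xi,\sigma')$-typical graph. With $v$ clusters and $j$ requirements, the number of valid choices is
\begin{equation}\label{eq:count}
(\sigma')^j\prod(\text{number of options})\pm\xi n^v .
\end{equation}
Indeed, typicality and Cauchy--Schwarz give $\big|\sum_{x,y}f(x)f'(y)(\mathbf 1[xy\text{ is an edge}]-\sigma')\big|\le\xi n^2$ for bounded $f,f'$. So the indicators can be replaced by $\sigma'$ one at a time, keeping all other clusters fixed.

\begin{claim}\label{cl:forward}
For a regular state of $G'$, there are $\Omega(\Psi D^{-g^-})$ embeddings of $\Phi$ with these properties: old blocks map into $M_0$, each $B\in\cA^-$ maps into $Y_B$, and no $B\in\cA$ maps to a clique that is bad for $Y_B$.
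\end{claim}
\begin{proof}
Each $x$-point, together with the $y$-points of its two old blocks, forms a cluster. By (T2), it has $\Theta(\sigma^2n)$ options with both blocks in $M_0$. The $y$-points of any other old block form a cluster, with $\Theta(\sigma n)$ options. Since $M_0$ is a packing, any one point of an option determines it up to $O(1)$ choices.

By (G2), $\Gamma$ has no edge inside a cluster and at most one edge between two clusters. Each edge of $\Gamma\cup\Gamma'$ must receive the colour of its block in $\cA^-$. Embed the clusters by \eqref{eq:count}, and then the remaining points one at a time by (T1). Each point outside $T$ contributes a factor $n$, each edge outside $T$ a factor $\Theta(\sigma)$, and each old block a further factor $\Theta(1/D)$. This gives $\Omega(\Psi D^{-g^-})$ maps.

Regard each remaining point as a cluster too, making $v$ clusters in all. The count above is at least $\sigma^{O(1)}n^v$. Only $O(n^{v-1})$ of the maps are not injective, and at most $\xi n^v$ use an edge of $\partial F$. The points of a block of $\cA$ lie in different clusters, so at most $\xi n^v$ maps send it to a bad clique.
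\end{proof}

\begin{claim}\label{cl:backward}
For any state of $G'\cup T$, there are $O(\Psi D^{-g^+})$ embeddings of $\Phi$ in $G$ that map the new blocks into $M_0$.
\end{claim}
\begin{proof}
The blocks of (G1) contain pairs of $T$, so there are $O(1)$ choices for the $x$-points. Take as clusters the sets of $y$-points of the new blocks in (G2). Each has $O(\sigma n)$ options. A cluster contains at most one point adjacent to an $x$-point. If it does contain one, it has only $O(\sigma^2n)$ options.

The pairs of $y$-points in old blocks give at most one edge between any two clusters, as there are no $4$-cycles in (G2). By \eqref{eq:count}, each such pair contributes a factor $\sigma$. There are then $O(1)$ choices for the $z$-points, and the other points of $\Gamma'$ are counted by the typicality of $G$. As before, points and edges contribute $n$ and $\sigma$, while each new block contributes $O(1/D)$.
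\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Take a regular state and an embedding $\phi$ from Claim~\ref{cl:forward}. In $M_0$, replace the images of the old blocks by those of the new blocks. Remove $\phi(B)$ from $Y_B$ for $B\in\cA^-$, and add $\phi(B)$ to $Y_B$ for $B\in\cA^+$. The result is a state of $G'\cup T$, and together with $\phi$ it determines the original state. No bad clique is used, so the weight is multiplied by $\Omega(D^{|\cA^+|-|\cA^-|})$. By Claim~\ref{cl:backward},
\[
q^\mu N(G')\cdot\Psi D^{-g^-}\cdot D^{|\cA^+|-|\cA^-|}=O\big(q^{\mu+1}N(G'\cup T)\cdot\Psi D^{-g^+}\big).
\]
The lemma follows from \eqref{eq:balance}.
\end{proof}

\section{Steiner System Construction and Analysis}\label{sec:main}

We may assume that $A\ge2\max\{h,\ell\}$. Put $a=1/(4A)$ and $b=a\alpha/10^5$.

There will be $L=O(\ln n)$ steps. Step $i$ has a parameter $\tau_i\ge n^{-\alpha/2}$, and we put $\sigma_i=\tau_i^a$. These parameters are deterministic. They are chosen in Section~\ref{sec:epochs}, and satisfy $\sum_i\sigma_i^{1/4}\le1/2$.

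Independently, give each pair the label $i$ with probability $\sigma_i$, for $1\le i\le L$, and otherwise no label. Let $\hat Z_i$ be the graph with label $i$. By Lemma~\ref{lem:near}(i), with probability $1-n^{-\omega(1)}$ it has a divisible subgraph $Z_i$ with $\Delta(\hat Z_i-Z_i)\le n^{1-\alpha}$. Choose $Z_i$ as a function of $\hat Z_i$ alone, taking $Z_i=\emptyset$ if there is no such subgraph. With probability $1-n^{-\omega(1)}$, the reserve $Z_i$ is $(n^{-\alpha/2},\sigma_i)$-typical. Put
\[
Y_i=\bigcup_{i'>i}Z_{i'},\qquad\hat Y_i=\bigcup_{i'>i}\hat Z_{i'},\qquad H_i=H^s_{n,k}\cup W_0\cup\dots\cup W_i .
\]
Here the $W_i$ are independent binomial sets of blocks. The set $W_0$ has density $p_0n^{2-s}$ for a constant $p_0$, and $W_i$ has density $\sigma_i^{1/4}n^{2-s}$ for $i\ge1$.

An \emph{$i$-packing} is a packing in $K_n-Y_i$ made of blocks of $H_i$. Our goal is an $L$-packing with empty leave.

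\subsection{The halving step}
We split a leave into an \emph{active} part $R$, which has small degrees, and a \emph{passive} part $J$. All unions describing a leave are disjoint.

\begin{lemma}[halving]\label{lem:step}
There is $C_1=C_1(s)\ge1$ such that for every $\zeta>0$ there are $k$ and $\tau_0>0$ with the following property. Let $\tau=\tau_i\le\tau_0$, $m\ge1$ and $\Delta\le\tau n$, and suppose that
\begin{equation}\label{eq:cond}
\tau^{1/b}\le m/n^2\le\tau\qquad\text{and}\qquad y:=\sum_{i'>i}\sigma_{i'}\le\tau^b .
\end{equation}
Let $\cJ$ be a family of graphs, each with at most $j$ edges. Define two events.
\begin{itemize}
\item[$\cE$:] Some $(i-1)$-packing has leave $R\cup J$, with $|R|\le m$, $\Delta(R)\le\Delta$ and $J\in\cJ$.
\item[$\cE'$:] Some $i$-packing has leave $R'\cup J\cup J'$, with $|R'|\le m/4+C_1j$, $\Delta(R')\le\Delta+n^{2/3}$, $J\in\cJ$ and $|J'|\le\tau^{1/500}m$.
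\end{itemize}
Then $\Pr(\cE'\text{ fails})\le2\Pr(\cE\text{ fails})+n^{-\zeta}$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_i$ and $Z=Z_i$. Put $\delta=\tau^{1/10}$, $\kappa=\lceil\tau^{-1/20}\rceil$ and $\eta=1/(16C_1)$. If $m<n$ then $\tau\le n^{-b}$ by \eqref{eq:cond}, so in all cases $\tau^m\le n^{-b}$. The number of possible graphs $R$ is at most $(en^2/m)^m\le\tau^{-2m/b}$.

Condition on the graphs $\hat Z_{i'}$ with $i'>i$. Then $\hat Z_i$ is a binomial subgraph of $K_n-\hat Y_i$ with density $\sigma'=\sigma/(1-y)$. Below, \emph{measure} refers to this law. Under it, $Z$ is $\sigma'$-spread. Let $\Omega_e$ be the set of blocks through $e$ whose caps avoid $\hat Y_i$. Excluding an event of probability $n^{-\omega(1)}$, every pair $e$ has
\begin{equation}\label{eq:omega}
|\Omega_e|=(1\pm n^{-1/4})(1-y)^{\ell-1}\binom{n-2}{s-2},\qquad\text{so}\qquad D=(1\pm\delta)(\sigma')^{\ell-1}|\Omega_e| .
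\end{equation}

\smallskip\noindent\emph{Classes of reserves.}
For each $R$ with $|R|\le m$ and $\Delta(R)\le\Delta$, let $\cF_R$ be the set of values of $\hat Z_i$ for which $Z$ is $(n^{-\alpha/2},\sigma)$-typical and some $(i-1)$-packing has leave $R\cup J$ with $J\in\cJ$. Such a packing has no block containing a pair of $R$. Hence
\begin{equation}\label{eq:indep}
\cF_R\text{ does not depend on the lists of the pairs in }R .
\end{equation}
By Markov's inequality, $\bigcup_R\cF_R$ has measure at least $1/2$, except with probability $2\Pr(\cE\text{ fails})+n^{-\omega(1)}$.

We divide $\cF_R$ into \emph{classes} by a fixed rule. While the unassigned part has measure at least $\tau^{3m/b}$, apply Lemma~\ref{lem:core} to $Z$ conditioned on this part, with $u=1+\delta$. This gives a core $S_0$, and the unassigned values with $S_0\subseteq Z$ become a class. Within a class, $Z-S_0$ is $(1+\delta)\sigma'$-spread, and
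\[
|S_0|\le\frac{6m\ln(1/\tau)}{b\delta}\le\tau^{-1/5}m .
\]
Summed over all $R$, the unassigned measure is at most $\tau^{m/b}=o(1)$.

\smallskip\noindent\emph{Using the lists.}
Fix $R$ and a class. At most $2|S_0|/(\sqrt\tau n)$ points have degree above $\sqrt\tau n$ in $S_0$. They meet at most $2\tau^{3/10}m\le\eta m$ pairs of $R$. Let $R^*$ consist of the other pairs of $R$.

Draw $Z$ from the class, and fill an array with $\kappa$ cells for each $e\in R^*$, one cell at a time. A cell in row $e$ receives a block through $e$, chosen uniformly subject to two conditions:
\begin{itemize}
\item its cap lies in $Z-S_0$ and is edge-disjoint from all earlier caps;
\item each of its points outside $e$ has been used in this role fewer than $\sqrt\tau n$ times.
\end{itemize}
The caps form a graph of maximum degree $O(\sqrt\tau n)$. The second condition excludes $O(\kappa\sqrt\tau n)$ points. The graph $S_0$ meets $O(\sqrt\tau n^{s-2}+|S_0|n^{s-4})$ caps on $e$. In all, $O(\tau^{9/20}n^{s-2})\le\delta D$ caps are excluded, so each cell has $(1-O(\delta))D$ choices.

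Prescribe blocks for any set of cells, and let $S$ be a graph disjoint from $S_0$ and from the prescribed caps. By \eqref{eq:omega} and the spread within the class,
\begin{equation}\label{eq:cells}
\Pr(\text{the cells are as prescribed and }S\subseteq Z)\le(2\sigma)^{|S|}\prod_{\text{cells}}\frac{e^{O(\delta)}}{|\Omega_e|}.
\end{equation}
As $\delta\kappa=O(1/\kappa)$, Lemma~\ref{lem:hit} applies to any set of rows of this array.

Now reveal the first entry $x_e$ of the list of each $e\in R^*$. By \eqref{eq:indep}, these entries are independent and uniform. Each lies outside $\Omega_e$ with probability at most $2\ell\tau^b$. So more than $\eta m$ of them do so with probability at most $(2e\ell\tau^b/\eta)^{\eta m}\le\tau^{b\eta m/2}$. Apply Lemma~\ref{lem:hit} to the rows with $x_e\in\Omega_e$. Except with probability $\tau^{b\eta m/3}$ in total, we obtain $I\subseteq R^*$ that satisfies \eqref{eq:hit} and has $|R-I|\le4\eta m$.

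Call the class \emph{successful} if this happens for at least one of the $k$ list positions. The expected total measure of the unsuccessful classes, over all $R$, is at most $\tau^{(b\eta k/3-2/b)m}$. For large $k$ this is at most $n^{-2\zeta}$. We now fix $H_{i-1}$, and may assume that the union of the successful classes has measure at least $1/4$.

In a successful class, condition on $f_I=x_I$, and let $C$ be the union of the caps of the blocks $x_e$, $e\in I$. By \eqref{eq:hit} and \eqref{eq:cells},
\[
\Pr(S\subseteq Z-S_0-C\mid f_I=x_I)\le4\exp(2\tau^{1/400}m)\,(2\sigma)^{|S|}.
\]
Lemma~\ref{lem:core}, with $u=10$, gives a second core $S_1$. Since $10>4$, it satisfies $|S_1|\le3\tau^{1/400}m$, even when this bound is below $1$. After conditioning also on $S_1\subseteq Z$, the graph $Z-S_0-C-S_1$ is $20\sigma$-spread.

The first core $S_0$ is too large to leave uncovered, so we average over the classes. Draw a value of $\hat Z_i$ conditioned to lie in a successful class, and select such a class containing it. The core $S_0$ of this class lies in the reserve drawn, so it is $8\sigma$-spread. Then draw $Z$ afresh from the conditional law just defined for that class. Under this mixture,
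\begin{equation}\label{eq:mix}
Z-C-S_1\text{ is $28\sigma$-spread.}
\end{equation}
For each outcome, take a packing witnessing membership in $\cF_R$, and add the blocks $x_e$, $e\in I$. The result is a packing in $K_n-Y_i$, made of blocks of $H_{i-1}$, with leave
\[
G\cup U,\qquad\text{where }G=Z-C\text{ and }U=(R-I)\cup J .
\]

\smallskip\noindent\emph{Covering the reserve.}
As $\Delta(C)=O(\sqrt\tau n)$, $\sigma^h\ge\tau^{1/8}$ and $\sigma^A=\tau^{1/4}$, the graph $G$ is $(\sigma^A/2,\sigma)$-typical. We choose a $(\sigma^{-1/2}/D)$-spread packing $X$ in $G$, in one of two ways.

If $m\ge n^{2-\alpha/3}$, use Lemma~\ref{lem:near}(ii). This leaves at most $\tau m$ edges of $G$ uncovered. In this case put $G_0=\emptyset$.

If $m<n^{2-\alpha/3}$, then $\sigma\le n^{-ab\alpha/3}$. We first make $G$ divisible. Since $K_n-Y_i$ is divisible, so is $G\cup U$. If $U=\emptyset$, put $G_0=\emptyset$. Otherwise take a path through the points of $U$, adding a point if there are only two, and add a chord forming a triangle. This graph is connected and not bipartite, so some integer weighting of its edges has the same degrees as $U$. Reduce the weights modulo $s(s-1)$. We obtain a multigraph of bounded degree, with $O(|U|)$ edges, whose degrees agree with those of $U$ modulo $s-1$ and whose size agrees with $|U|$ modulo $\ell$.

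Greedily choose edge-disjoint caps in $G$ on the edges of this multigraph, avoiding points already used $\sqrt n$ times. Their union $G_0$ has $O(|U|)$ edges and maximum degree $O(\sqrt n)$, and $G-G_0$ is divisible. Let $X$ be a uniform decomposition of $G-G_0$. It has the required spread by Theorem~\ref{thm:spread}.

In either case, delete from $X$ the blocks meeting $S_1$. By \eqref{eq:mix}, over all the random choices, $X$ is spread with parameter
\[
(28\sigma)^\ell\,\sigma^{-1/2}/D=O(\sigma^{1/2}n^{2-s}).
\]
Apply Lemma~\ref{lem:sprinkle} with $\gamma=\sigma^{1/10}$ and the least $t$ such that $\gamma^tn^2\le\tau m$. By \eqref{eq:cond}, $t=O(1)$. This needs density $O(\sigma^{3/10}n^{2-s})$. It fails with probability at most $n^{-ab/20}$, because $\gamma^tn^2\ge\sqrt n$ if $m\ge n$, and $\gamma\le n^{-ab/10}$ otherwise. For small $\tau_0$, the set $W_i$ contains $\lceil40\zeta/(ab)\rceil$ independent trials. So with probability at least $1-n^{-2\zeta}$, some outcome has $|X\setminus W_i|\le\tau m$.

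For that outcome, add $X\cap W_i$ to the packing, and put $R'=(R-I)\cup G_0$. Then $|R'|\le C_1(4\eta m+j)$ for a constant $C_1$ depending only on $s$, and $\Delta(R')\le\Delta+n^{2/3}$. Apart from $R'$ and $J$, the leave has at most $\ell|S_1|+(\ell+1)\tau m\le\tau^{1/500}m$ edges.
\end{proof}

\subsection{Points of high degree}
Let $\rho_0>0$ be a small constant, chosen after $k$. We will have $p_0=O(\ln(1/\rho_0))$.

\begin{lemma}[cleaning]\label{lem:clean}
Let $n^{-\alpha/2}\le\rho\le\rho_0$, $\theta=\rho^{1/4000}$ and $m\le\rho n^2$. Suppose that an $i$-packing whose leave has at most $m$ edges exists with probability at least $1/2$. Then, outside an event of probability $n^{-\omega(1)}$, whenever one exists there is also an $i$-packing with leave $R\cup J$, where
\[
|R|\le C_2m/\theta,\qquad\Delta(R)\le\rho^{1/3}n/2,\qquad|J|\le m,\qquad\Delta(J)\le\theta n/4 .
\]
Here $C_2$ depends only on $s$.
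\end{lemma}
\begin{proof}
We first establish two properties of $H_i$.

Let $L_u$ be a largest packing in $K_n-\hat Y_i$ made of blocks of $H_i$ through the point $u$. Let $f_u$ count the edges of $K_n-\hat Y_i$ at $u$ that it misses. From an $i$-packing as in the hypothesis, delete the $O(n^{2-\alpha}\ln n)$ blocks meeting $\hat Y_i$. This shows that $\sum_uf_u\le3\rho n^2$ with probability at least $1/2-o(1)$. By symmetry, $\Pr(f_u\le6\rho n)\ge1/5$ for every $u$.

Changing one label, one list entry, or one block of some $W_{i'}$ changes $|L_u|$ by at most $1$. The event $|L_u|\ge t$ is certified by $(\ell+1)t$ of these variables. By the inequalities of Talagrand and Chernoff, with probability $1-n^{-\omega(1)}$ all $f_u$ are at most $7\rho n$. Hence:
\begin{enumerate}[(P1)]
\item For every $u$, the packing $L_u$ misses at most $8\rho n$ edges of $K_n-Y_i$ at $u$.
\end{enumerate}

Put $\beta=\rho^{4/5}$ and $t=\lceil\sqrt\beta n\rceil$. With probability $1-n^{-\omega(1)}$ we also have:
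\begin{enumerate}[(P2)]
\item Let $V$ be a set of at most $\beta n$ points, and let $z\notin V$. There are no $2t$ distinct blocks $B_1,B'_1,\dots,B_t,B'_t\in H_i$ such that each $B_g$ contains $z$, each $B'_g$ meets $V$, and $B_g\cap B'_g$ contains a pair disjoint from $V\cup\{z\}$.
\end{enumerate}
Indeed, $H_i$ is $\lambda n^{2-s}$-spread with $\lambda=O(k+\ln(1/\rho_0))$. There are at most $\beta n^{2s-3}$ candidates for $(B_g,B'_g)$. The expected number of violations is thus at most $n(e/\beta)^{\beta n}(\lambda^2\beta n)^t/t!=n^{-\omega(1)}$.

Now let $M$ be an $i$-packing whose leave has at most $m$ edges. Let $V$ be the set of points with degree above $\theta n/4$ in the leave, so that $|V|\le8m/(\theta n)\le\beta n$. For each $u\in V$, delete from $L_u$ the blocks containing another point of $V$. Then delete the blocks that share a pair with a remaining block of another $L_v$, $v\in V$. A block shares pairs with at most $\ell$ blocks of a packing. So (P2), applied to $u$ and $V\setminus\{u\}$, shows that $L_u$ loses $O(t)$ blocks in all. The surviving blocks form a packing $M'$.

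Delete from $M$ every block that meets $V$ or shares a pair with $M'$, and add $M'$. Let $J$ consist of the pairs in both the old and the new leave that are disjoint from $V$. Let $R$ be the rest of the new leave. The bounds on $J$ are immediate, and $|R|=O(|V|n)=O(m/\theta)$.

By (P1), a point of $V$ has degree $O(t)$ in $R$. For $z\notin V$, consider the deleted blocks through $z$. At most $|V|$ of them meet $V$, and at most $s|V|$ share with $M'$ a pair containing $z$. By (P2), there are at most $\ell t$ others. Thus $\Delta(R)=O(t)=O(\rho^{2/5}n)$.
\end{proof}

\subsection{The epochs}\label{sec:epochs}
With probability $1-n^{-\omega(1)}$, the graph $K_n-Y_0$ is $(o(1),\sigma)$-typical for some $\sigma\ge1/2$. Apply Lemma~\ref{lem:near}(ii), and then Lemma~\ref{lem:sprinkle} with $\gamma=1/10$ and $t=O(\ln(1/\rho_0))$. For a suitable $p_0=O(\ln(1/\rho_0))$, with probability $1-n^{-\omega(1)}$ there is a $0$-packing whose leave has at most $\rho_0n^2$ edges.

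An epoch begins with a deterministic bound $m\ge1$ on the size of the leave, initially $m=\rho_0n^2$. Put
\[
\rho=\max\{m/n^2,n^{-\alpha/2}\}\qquad\text{and}\qquad\theta=\rho^{1/4000}.
\]

\subsubsection{Phase 1}
Apply Lemma~\ref{lem:clean}, obtaining a leave $R\cup J$.

\subsubsection{Phase 2}
Take $R$ as the active part, with size bound $m'=C_2m/\theta$, and $J$ as the passive part. While $m'\ge8C_1m$, apply Lemma~\ref{lem:step} with $\tau=\rho^{1/3}$, with $m'$ in place of $m$, and with $j=2m$. Each step halves $m'$, and we add its graph $J'$ to the passive part. The family $\cJ$ consists of all graphs consistent with the bounds obtained so far. The graphs $J'$ have at most $2\rho^{1/1500}C_2m/\theta\le\theta m$ edges in total, so the choice $j=2m$ is valid throughout.

\subsubsection{Phase 3}
Move the graph $J$ of Phase~1 into the active part. This part now has at most $m'=9C_1m$ edges and maximum degree at most $\theta n/2$. Put $j=\theta^{1/550}m$. While $m'\ge\max\{1,4C_1j\}$, apply Lemma~\ref{lem:step} with $\tau=\theta$, again halving $m'$. The passive part never has more than $\theta m+18C_1\theta^{1/500}m\le j$ edges.

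At the end, the leave has at most $(4C_1+1)j\le\theta^{1/600}m$ edges. The next epoch begins with the bound $\theta^{1/600}m$. We stop when the bound falls below $1$, at which point the leave is empty.

\subsubsection{Analysis and parameter choices}
An epoch has $O(\ln(1/\theta))$ steps, and it decreases $\ln m$ by $\ln(1/\theta)/600$. So $2^L\le n^{C_3}$ for a constant $C_3$ depending only on $s$. Take $\zeta=C_3+1$, then take $k$ and $\tau_0$ from Lemma~\ref{lem:step}, and finally take $\rho_0$ sufficiently small. We check the hypotheses of that lemma.

Always $n^{-\alpha/2}\le\rho\le\tau\le\theta\le\tau_0$. The active part begins Phases~2 and~3 with maximum degree at most $\tau n/2$. It gains $O(n^{2/3}\ln n)$ in a phase, so its degrees stay below $\tau n$.

Clearly $m'\le\tau n^2$. If $\rho=m/n^2$, then $m'/n^2\ge\rho^2\ge\tau^{1/b}$. Otherwise $\rho=n^{-\alpha/2}$, and $\tau^{1/b}\le n^{-2}\le m'/n^2$.

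From one epoch to the next, $\rho$ is raised to a fixed power greater than $1$, until it reaches $n^{-\alpha/2}$. After that, $O(1)$ epochs remain. So the densities $\sigma_i$ in the current and all later epochs sum to $O(\theta^a\ln(1/\theta))\le\rho^b\le\tau^b$. This verifies \eqref{eq:cond}. In the same way, $\sum_i\sigma_i^{1/4}\le1/2$.

Each step at most doubles the failure probability and adds $n^{-\zeta}$. Each application of Lemma~\ref{lem:clean} adds $n^{-\omega(1)}$. The failure probability is therefore $O(2^Ln^{-\zeta})=o(1)$ at all times, which also verifies the hypothesis of Lemma~\ref{lem:clean}.

Thus $H_L$ a.a.s.\ contains a decomposition of $K_n-Y_L=K_n$. The union of the $W_i$ is a binomial set of density at most $(p_0+1)n^{2-s}$. Lemma~\ref{lem:compare} replaces it by a constant number of further list entries, and Theorem~\ref{thm:main} follows. \qed

\section{Extension to the semirandom and binomial models}\label{sec:ext}

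\begin{proof}[Proof of Theorem~\ref{thm:semi}]
The player generates $H^s_{n,k}$. Each point $u$ keeps a queue containing $k$ copies of every pair $uv$ with $v>u$. Given an offer, the player extends it at random to an $(s-1)$-set $Q$ and picks a uniformly random $u\in Q$. If the queue of $u$ begins with $uv$ and $v\notin Q$, the player plays $Q\cup\{v\}$ and removes that copy of $uv$. Otherwise the round is not used.

Given $u$, the set $Q\setminus\{u\}$ is uniform. So the blocks played are independent, and each is uniform among the blocks through its pair. By the Chernoff bound, all queues are a.a.s.\ empty after $2kn^2$ rounds. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thr}]
Let each pair select each block through it independently with probability $(C/\ell)n^{2-s}\ln n$. The selected blocks form a binomial set of density at most $Cn^{2-s}\ln n$. For large $C$, a.a.s.\ every pair selects at least $k$ blocks. Given these numbers, the selections are independent and uniform, so they can be coupled to contain $H^s_{n,k}$.
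\end{proof}

It is natural to expect that Theorem~\ref{thm:main} holds for $(n,s,t)$-Steiner systems with $t\ge3$, when every $t$-set has a list. We have not proved this. Step (G2) regroups the pairs at a point freely, which relies on the link of a point being a matching.

\end{document}
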